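\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,bm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dV}{\dot{\mathcal V}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
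\newcommand{\bw}{\mathbf w}
\newcommand{\bn}{\mathbf n}
\newcommand{\mm}{\mathbf m}
\newcommand{\bU}{\mathbf U}
\newcommand{\bB}{\mathbf B}
\newcommand{\bM}{\mathbf M}
\newcommand{\bI}{\mathbf I}
\newcommand{\bT}{\mathbf T}
\newcommand{\bz}{\bm\zeta}
\newcommand{\bp}{\bm\psi}
\newcommand{\ns}{\nabla^{\mathrm s}}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stability of acoustically driven bubbles]{Nonlinear stability and the onset of shape oscillations for acoustically driven bubbles in a viscous fluid with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A gas bubble driven by a periodic pressure can pulsate radially according to the Rayleigh--Plesset equation. We determine when such a pulsation, of arbitrary amplitude, is stable for the three-dimensional incompressible Navier--Stokes equations with a free capillary surface. No symmetry is imposed on the perturbation. We show that translational and swirling motions never destabilize a pulsation. Apart from a marginal case, finitely many one-dimensional Floquet problems then decide between nonlinear asymptotic stability and loss of the spherical shape. Weak driving is stable at every frequency, and slow driving is stable at every amplitude. For small viscosity, we prove that the classical formula for the onset of parametric shape oscillations is the sharp threshold of the nonlinear problem. The critical pressure is linear in the viscosity away from the Minnaert resonance and quadratic at resonance.
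\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In contrast-enhanced ultrasound and in sonoluminescence, a micro-bubble is driven over many acoustic cycles, often near resonance and at large amplitude. The measurements are usually interpreted with the Rayleigh--Plesset equation, which presupposes that the bubble stays spherical. This assumption fails above a critical driving pressure, where the pulsation excites surface waves parametrically. The instability has been observed for micro-bubbles \cite{versluis}, and it bounds the parameter range of single-bubble sonoluminescence \cite{BHL}. It is therefore important to know for which driving pressures the spherical model describes the actual three-dimensional flow.

The physical literature treats this question by linearization. Plesset \cite{plesset} derived an equation of Hill type for each spherical harmonic in an inviscid liquid. Prosperetti \cite{prosperetti} found its viscous counterpart, in which the surface amplitude is coupled to a diffusion equation for the vorticity. Threshold formulas are obtained by discarding the vorticity or confining it to a boundary layer \cite{EC,FN,BHL}, and the complete system has been solved numerically in \cite{HP}. The drag on a translating bubble of variable radius is computed in limiting regimes in \cite{ML}, and self-propulsion caused by shape oscillations is studied in \cite{BE}.

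The mathematical theory of bubble resonances concerns the linearization at rest. The Minnaert resonance was analyzed by layer potentials in \cite{AFGLZ}. Ammari, Fu, Jing and Li \cite{AFJL}, whose paper is the starting point of the present one, included viscosity and surface tension. They isolate the Minnaert branch by a non-resonance condition that excludes the capillary-viscous surface modes. Breathing and surface modes in an inviscid compressible liquid are treated in \cite{SW,LS}. For a sphere at rest these modes are uncoupled, so the transfer of energy between them lies outside the scope of those works.

Nonlinear stability of a bubble in an unbounded liquid has been proved under radial symmetry, for a heat-conducting gas. Equilibria are treated in \cite{BV,LW1}, and pulsations of small amplitude in \cite{LW2}. Lai and Weinstein list non-spherical perturbations and strong forcing as open problems \cite{LW1,LW2}, and show in \cite{LW3} that a viscous theory of non-spherical motion has to include vorticity. Without symmetry, stability is known for related configurations, such as a bounded drop near rest \cite{solonnikov}, a horizontal layer \cite{beale}, and a weakly vibrated periodic layer \cite{ATWY}.

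We consider the free boundary Navier--Stokes equations for an unbounded incompressible liquid, with a gas pressure that depends only on the bubble volume. The radial linearization of this model at rest has exactly the leading-order resonant frequencies found in \cite{AFJL}. Our main result, Theorem~\ref{thm:main}, applies to every stable periodic solution of the Rayleigh--Plesset equation. If Prosperetti's system has no neutral or growing Floquet solution of degree $\ell\ge2$, then every small three-dimensional perturbation exists globally and decays, up to a translation of the bubble. If it has a growing one, then arbitrarily small perturbations carry the bubble a fixed distance away from all balls. Only finitely many degrees have to be checked.

We then decide this alternative in several regimes. In particular, let the density and the rest radius be one, let the viscosity $\nu$ be small, and let the driving frequency $\omega$ be close to twice the frequency $\Omega_n$ of the $n$th surface mode. Corollary~\ref{cor:pressure} shows that the pressure amplitude separating stability from instability is asymptotically
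\begin{equation}\label{Ac}
A_c=\frac{4\,|\omega^2-4\ii\nu\omega-\Omega_M^2|}{(4n-1)\Omega_n}
\sqrt{\nu^2(n+2)^2(2n+1)^2+\Big(\frac\omega2-\Omega_n\Big)^2},
\end{equation}
where $\Omega_M$ is the Minnaert frequency. This agrees to leading order with the formal prediction of \cite{FN}. To our knowledge, neither the nonlinear stability nor the nonlinear shape instability of a driven viscous bubble has been proved before.

There are two main difficulties. First, the liquid is unbounded, so there is no spectral gap and one cannot expect exponential decay. We use instead a space-time estimate in homogeneous norms, which holds because the strain of the radial flow decays like $|x|^{-3}$. Second, surface tension does not act on the translational mode, and the pulsation can feed energy into it. We control this mode at every amplitude and every viscosity by a maximum principle for a cumulative impulse (Lemma~\ref{lem:translation}).

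Section~\ref{sec:setup} states the problem and writes it as an evolution equation on a fixed space. Section~\ref{sec:analysis} contains the linear estimate, the reduction to shape modes, and the main theorem. Section~\ref{sec:examples} treats weak driving, slow driving and small viscosity. Section~\ref{sec:discussion} describes what remains open. The appendix contains the estimates of the nonlinear terms.

\section{Problem set-up}\label{sec:setup}

\subsection{Physical setting}

The liquid has density one, viscosity $\nu>0$ and surface tension $\sigma>0$. The bubble $D(t)$ has outward unit normal $\bn$ and normal velocity $V_{\bn}$. The gas pressure is $p_g(|D(t)|)$, where $p_g$ is smooth on $(0,\infty)$. The standard example is the polytropic law $p_g(V)=\mathrm{const}\cdot V^{-\varkappa}$ with $\varkappa\ge1$. The driving pressure $p_\infty$ is smooth and $T$-periodic, and $\omega:=2\pi/T$. With $\bT(p,\bu):=-p\bI+2\nu\ns\bu$, where $\ns$ is the symmetric gradient, the equations are
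\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\partial_t\bu+\bu\cdot\nabla\bu=\nabla\cdot\bT(p,\bu),\qquad\nabla\cdot\bu=0&&\text{in }\R^3\setminus\overline{D(t)},\\
&V_{\bn}=\bu\cdot\bn,\qquad\bT(p,\bu)\bn=(\sigma\nabla\cdot\bn-p_g)\bn&&\text{on }\partial D(t),\\
&\bu\to0,\qquad p\to p_\infty(t)&&\text{as }|x|\to\infty.
\end{aligned}\right.
\end{equation}
A ball of radius $R(t)$, with the velocity $a(t)x/|x|^3$ and $a:=R^2\dot R$, solves \eqref{NS} if and only if $R$ solves the Rayleigh--Plesset equation
\begin{equation}\label{RP}
R\ddot R+\frac32\dot R^2+\frac{4\nu\dot R}{R}+\frac{2\sigma}{R}=p_g\Big(\frac{4\pi}3R^3\Big)-p_\infty(t).
\end{equation}

\begin{definition}
A \emph{pulsation} is a positive $T$-periodic solution $R$ of \eqref{RP}. It is \emph{radially stable} if both Floquet multipliers of the linearization of \eqref{RP} at $R$ have modulus less than one.
\end{definition}

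The period $T$ need not be minimal, so subharmonic responses are included.

\subsection{Reference coordinates and the mathematical formulation}

Fix a pulsation $R$. Let $\Pi_\ell$ be the projection onto the spherical harmonics of degree $\ell$, and let $\nabla_S$ and $\Delta_S$ be the gradient and the Laplacian on $\Sp$. We describe the bubble by a center $\xi(t)$ and a function $h(t,\cdot)$ on $\Sp$:
\[
D(t)=\{\xi+r\theta:\ \theta\in\Sp,\ 0\le r<\varrho\},\qquad\varrho^3=R^3+3h,\qquad\Pi_1h=0.
\]
Every domain close to a ball has this form, by the implicit function theorem. Put
\[
\phi:=-\frac{a}{|x-\xi|},\qquad\bU:=\nabla\phi,\qquad\bw:=\bu-\bU,\qquad q:=p-p_\infty+\partial_t\phi+\tfrac12|\bU|^2.
\]
The momentum equation and the stress condition become
\begin{equation}\label{weq}
\begin{aligned}
&(\partial_t+\bu\cdot\nabla)\bw+\bw\cdot\nabla\bU=\nabla\cdot\bT(q,\bw),\\
&\bT(q,\bw)\bn=\mathbf g:=\big(\sigma\nabla\cdot\bn-p_g+p_\infty-\partial_t\phi-\tfrac12|\bU|^2\big)\bn-2\nu(\nabla\bU)\bn.
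\end{aligned}
\end{equation}

Let $\cO:=\{y=s\theta:s>1\}$. Fix a linear extension $h\mapsto\hat h$, supported in $s\le2$ and bounded from $H^{k-1/2}(\Sp)$ to $H^k(\cO)$ for $k=3,4$. The liquid domain is the image of $\cO$ under $\xi+\Phi$, where
\[
\Phi(t,y):=\big(s^3-1+R^3+3\hat h\big)^{1/3}\theta.
\]
For $h=0$, these are Lagrangian coordinates for the radial flow. As in \cite{beale}, we transform vector fields so that fluxes are preserved:
\begin{equation}\label{piola}
\bw(\xi+\Phi)=\bB\bv,\qquad\bp(\xi+\Phi)=\bB\bz,\qquad\bB:=\frac{\nabla\Phi}{\det\nabla\Phi}.
\end{equation}
Then $\nabla\cdot\bv=0$. The flux of $\bU$ per unit solid angle is $a$, so the kinematic condition reads
\begin{equation}\label{kin}
\partial_th=\bv\cdot\theta-\dot\xi\cdot\mathbf N\quad\text{on }\Sp,\qquad\mathbf N:=\varrho^2\theta-\varrho\nabla_S\varrho.
\end{equation}
The right-hand side must be annihilated by $\Pi_1$. For small $h$ this determines $\dot\xi$ from $(\bv,h)$.

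Let $H_\sigma$ be the space of divergence-free fields in $L^2(\cO)$, with no boundary condition, and let $\mathbb P$ be the orthogonal projection onto it. Set $V_\sigma:=H_\sigma\cap H^1(\cO)$. Our unknown is the momentum
\[
\mm:=\mathbb P(\bM\bv),\qquad\bM:=(\det\nabla\Phi)\,\bB^\top\bB.
\]
If $\bz\in V_\sigma$ is independent of time and $\bp$ is given by \eqref{piola}, then $(\mm,\bz)_{L^2}=\int\bw\cdot\bp\,dx$. By the transport theorem, the weak form of \eqref{weq} is
\begin{equation}\label{weak}
\frac d{dt}(\mm,\bz)_{L^2}=\int_{\R^3\setminus D}\Big[\bw\cdot(\partial_t+\bu\cdot\nabla)\bp-(\bw\cdot\nabla\bU)\cdot\bp-2\nu\ns\bw:\ns\bp\Big]dx-\int_{\partial D}\mathbf g\cdot\bp\,dS.
\end{equation}
Test fields with nonzero flux are allowed. They express the condition that $q$ vanishes at infinity.

Let $H^k_*:=H^k(\Sp)\cap\ker\Pi_1$, normed by means of $\Lambda:=(1-\Delta_S)^{1/2}$. Let $\dot V_\sigma\subset L^6$ be the completion of $V_\sigma$ in the norm $\|\nabla\cdot\|_{L^2}$ of the full gradient. For $z=(\mm,h)$ we use the spaces
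\[
\cH:=H_\sigma\times H^1_*,\qquad\cV:=V_\sigma\times H^{3/2}_*,\qquad\dV:=\dot V_\sigma\times H^{3/2}_*.
\]
Duals are taken with $\cH$ as pivot space, so that $\dV'\subset\cV'=V_\sigma'\times H^{1/2}_*$. We also use the norm
\[
\|z\|_\cZ^2:=\|s^{-3/2}\mm\|_{L^2}^2+\|h\|_{H^1}^2.
\]
By Hardy's inequality and Rellich's theorem, bounded sets of $\dV$ are precompact in this norm.

Rotations act on all these spaces. A subscript $2$ denotes the subspace of elements whose derivatives of order at most two along the rotation group lie in the same space. With $Y^p:=L^p((1,\infty),s^2ds;H^2(\Sp))$, the norm of $\cV_2$ is equivalent to
\[
\|\mm\|_{Y^2}+\|\nabla\mm\|_{Y^2}+\|h\|_{H^{7/2}}.
\]
It controls the interface in $C^2$ and the velocity in $H^1\cap L^\infty$. A \emph{solution} of \eqref{NS} near the pulsation is a function $z$, continuous in $\cV_2$ and continuously differentiable in $\cV_2'$, that satisfies \eqref{kin} and \eqref{weak}. The next lemma is proved in Appendix~\ref{app}.

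\begin{lemma}\label{lem:structure}
The map $(\bv,h)\mapsto(\mm,h)$ is a diffeomorphism near $0$ in $\cV_2$. At $h=0$, its inverse $\bv=S(t)\mm$ is positive and self-adjoint on $H_\sigma$. It is an isomorphism of each of $H_\sigma$, $V_\sigma$ and $\dot V_\sigma$, and $\|s^{-3/2}\bv\|_{L^2}\le C\|s^{-3/2}\mm\|_{L^2}$. Equations \eqref{kin} and \eqref{weak} have the form
\begin{equation}\label{abstract}
\dot z+\cA(t)z=\cN(t,z).
\end{equation}
Here $\cA:\R\to\cL(\dV,\dV')$ is smooth, $T$-periodic, and commutes with $O(3)$. The map $\cN$ is $T$-periodic, is smooth for $z$ near $0$ in $\cV_2$ with values in $\cV_2'$, and satisfies
\begin{equation}\label{Nest}
\|\cN(t,z)\|_{\dV_2'}\le C\|z\|_{\cV_2}\|z\|_{\dV_2}.
\end{equation}
Moreover, $|\dot\xi|\le C\|z\|_{\dV_2}$.
\end{lemma}

\subsection{The linearized problem}

Put $\eta:=h/R^2$. To first order,
\[
\varrho=R+\eta,\qquad\bn=\theta-\frac{\nabla_S\eta}R,\qquad\nabla\cdot\bn=\frac2R-\frac{(\Delta_S+2)\eta}{R^2},\qquad R^2\dot\xi\cdot\theta=\Pi_1(\bv\cdot\theta).
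\]
Since $\nabla\bU=a(\bI-3\theta\otimes\theta)/r^3$ with $r=|x-\xi|$, we have to the same order
\[
\mathbf g=\Big(\sigma\nabla\cdot\bn-p_g+p_\infty+\frac{\dot a}\varrho-\frac{a^2}{2\varrho^4}+\frac{4\nu a}{\varrho^3}+\dot R\,\dot\xi\cdot\theta\Big)\bn+\frac{6\nu\dot R}{R^4}\nabla_Sh.
\]
The bracket vanishes at $z=0$ by \eqref{RP}, and its linear part is
\begin{equation}\label{G}
\cG:=-\frac\sigma{R^4}(\Delta_S+2)h-\Big(\frac{\ddot R}{R^2}+\frac{12\nu\dot R}{R^4}\Big)h-p_g'\int_{\Sp}h+\frac{\dot R}{R^2}\Pi_1(\bv\cdot\theta).
\end{equation}
At $z=0$ the test field is carried by the radial flow, so that $(\partial_t+\bU\cdot\nabla)\bp=\bp\cdot\nabla\bU$. Since $\nabla\bU$ is symmetric, the first two terms on the right of \eqref{weak} cancel to first order. Hence
\begin{equation}\label{A}
\langle\cA z,(\bz,k)\rangle=2\nu\int_{r>R}\ns\bw:\ns\bp\,dx+\int_{\Sp}\Big(\cG\,\theta+\frac{6\nu\dot R}R\nabla_Sh\Big)\cdot\bz-(\bv\cdot\theta,k)_{H^1},
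\end{equation}
where $\bv=S\mm$ and \eqref{piola} is taken at $h=0$. In strong form, the linearized momentum equation is
\begin{equation}\label{lin}
\begin{aligned}
&\partial_t\bw+\bU\cdot\nabla\bw+\bw\cdot\nabla\bU+\nabla q=\nu\Delta\bw&&\text{for }r>R,\\
&\bT(q,\bw)\theta=\cG\,\theta+6\nu\dot RR^{-4}\nabla_Sh&&\text{for }r=R.
\end{aligned}
\end{equation}

\section{Analysis of the shape stability}\label{sec:analysis}

\subsection{A global estimate for the linearized problem}

In the linear theory, all spaces are complexified when needed. For $k$ on $\Sp$, let
\[
\cR k:=-\sum_{\ell\ge0}\frac1{\ell+1}\nabla\big(s^{-\ell-1}\Pi_\ell k\big)
\]
be the potential flow with normal trace $k$. The operator $\cR$ maps $H^{-1/2}$ to $H_\sigma$ and $H^{1/2}$ to $V_\sigma$. Its $L^2$-adjoint is $\cR^*\mm=\sum(\ell+1)^{-1}\Pi_\ell(\mm\cdot\theta)$.

\begin{lemma}\label{lem:garding}
There is a smooth periodic family $\mathsf S(t)$ of positive self-adjoint isomorphisms of $\cH$, which are also isomorphisms of $\cV$ and of $\dV$, such that
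\[
\Re\langle\cA z,\mathsf Sz\rangle\ge c\|z\|_{\dV}^2-C\|z\|_\cZ^2,\qquad|(\dot{\mathsf S}z,z)_\cH|\le C\|z\|_\cZ^2.
\]
Each $-\cA(t)$ generates an analytic semigroup on $\cV'$ with domain $\cV$, and on $\cV_2'$ with domain $\cV_2$.
\end{lemma}

\begin{proof}
For small $\eps>0$, set
\[
\mathsf Sz:=\big(S\mm,\ \sigma R^{-4}h\big)+\eps\big(\cR\Lambda h,\ \Lambda^{-1}(1-\Pi_1)\cR^*\mm\big).
\]
The second term is symmetric on $\cH$ and bounded on all three spaces, which gives the isomorphism properties. The bound for $\dot{\mathsf S}$ follows from $(\dot S\mm,\mm)=-(\dot\bM\bv,\bv)$ and $\dot\bM=O(s^{-3})$.

By \eqref{G}, $\cG-\sigma R^{-4}\Lambda^2h$ is bounded in $L^2(\Sp)$ by $C(\|h\|_{L^2}+\|\bv\|_{L^2(\Sp)})$. Test \eqref{A} with the first term of $\mathsf Sz$. The two terms containing $\Lambda^2h$ cancel in the real part. By Korn's inequality in an exterior domain \cite{KO}, what remains is at least
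\[
c\|\nabla\bv\|_{L^2}^2-C\big(\|\bv\|_{L^2(\Sp)}^2+\|h\|_{H^1}^2\big).
\]
The second term of $\mathsf Sz$ contributes at least
\[
\eps\big(\sigma R^{-4}\|h\|_{H^{3/2}}^2-C\|\nabla\bv\|_{L^2}\|h\|_{H^{3/2}}-C\|\nabla\bv\|_{L^2}^2-C\|h\|_{H^1}^2\big).
\]
Take $\eps$ small and use $\|\bv\|_{L^2(\Sp)}^2\le\delta\|\nabla\bv\|_{L^2}^2+C_\delta\|z\|_\cZ^2$. This proves the lower bound.

For large $\Re\lambda$, the form $\lambda(z,\mathsf S\,\cdot)_\cH+\langle\cA z,\mathsf S\,\cdot\rangle$ is thus coercive on $\cV$. So $(\lambda+\cA)z=F$ is uniquely solvable, with $\|z\|_\cV+|\lambda|\|z\|_{\cV'}\le C\|F\|_{\cV'}$. This gives the analytic semigroup. The estimate passes to $\cV_2'$ because $\cA$ commutes with rotations.
\end{proof}

We recall two facts from parabolic theory. The first is maximal $L^2$-regularity \cite{deSimon,PS}, combined with difference quotients in time. The second is local existence with smooth dependence on the data for fully nonlinear equations \cite[\S\S8.1--8.3]{lunardi}.

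\begin{proposition}\label{prop:parabolic}
Let $X_1\subset X_0$ be densely embedded Hilbert spaces. Let $\cA:\R\to\cL(X_1,X_0)$ be smooth, and suppose that each $-\cA(t)$ generates an analytic semigroup on $X_0$ with domain $X_1$.
\begin{itemize}
\item[(i)] For $z_0\in[X_0,X_1]_{1/2}$ and $F\in L^2(0,\tau;X_0)$, the problem $\dot z+\cA z=F$, $z(0)=z_0$, is well posed in $L^2(0,\tau;X_1)\cap H^1(0,\tau;X_0)$. If $F$ is smooth, then $z\in C^\infty((0,\tau];X_1)$. For $F=0$ we write $z(t)=\mathsf U(t)z_0$.
\item[(ii)] Let $\cN(t,z)$ be smooth for $z$ near $0$ in $X_1$, with values in $X_0$, and let it vanish to second order at $z=0$. For small $z_0\in X_1$, the problem $\dot z+\cA z=\cN(t,z)$, $z(0)=z_0$, has a solution in $C([0,T];X_1)\cap C^1([0,T];X_0)$, and
\begin{equation}\label{local}
\sup_{0\le t\le T}\|z(t)-\mathsf U(t)z_0\|_{X_1}\le C\|z_0\|_{X_1}^2.
\end{equation}
\end{itemize}
\end{proposition}

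The solution in (ii) is unique by (i), since $\cN$ has a small Lipschitz constant near zero. In our setting, (i) and the closed graph theorem show that $\mathsf U(T)$ is bounded from $\cH$ to $\cV$ and from $\cH_2$ to $\cV_2$.

\begin{definition}
A number $\lambda$ with $\Re\lambda\ge0$ is a \emph{Floquet exponent} if there is a nonzero $z\in C^\infty(\R;\dV)$, called a \emph{Floquet mode}, such that
\[
\dot z\in C^\infty(\R;\cV),\qquad\dot z+\cA z=0,\qquad z(t+T)=\ee^{\lambda T}z(t).
\]
\end{definition}

If $\ee^{\lambda T}\ne1$, a Floquet mode lies in $\cV$, because $z(T)-z(0)$ does. Then $\ee^{\lambda T}$ is an eigenvalue of $\mathsf U(T)$, so the real parts of the exponents are bounded. If $\ee^{\lambda T}=1$, the definition admits modes of infinite energy.

\begin{proposition}\label{prop:global}
Let $\gamma\ge0$, and suppose that no Floquet exponent satisfies $\Re\lambda\ge\gamma$. Then the solutions of $\dot z+\cA z=F$, $z(0)=z_0$, satisfy
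\begin{equation}\label{global}
\sup_{0\le t\le\tau}\ee^{-2\gamma t}\|z\|_\cH^2+\int_0^\tau\ee^{-2\gamma t}\|z\|_{\dV}^2\,dt\le C\|z_0\|_\cH^2+C\int_0^\tau\ee^{-2\gamma t}\|F\|_{\dV'}^2\,dt,
\end{equation}
with $C$ independent of $\tau$. The same holds in the spaces with subscript $2$.
\end{proposition}

\begin{proof}
\emph{Periodic functions.} Fix $\beta_1>\gamma$. We claim that
\begin{equation}\label{periodic}
\|p\|_{L^2(0,T;\dV)}\le C\|(\partial_t+\lambda+\cA)p\|_{L^2(0,T;\dV')}
\end{equation}
for all $T$-periodic $p\in L^2_{\rm loc}(\cV)\cap H^1_{\rm loc}(\cV')$, uniformly for $\gamma\le\Re\lambda\le\beta_1$ and $|\Im\lambda|\le\omega/2$.

Otherwise there are $\lambda_n\to\lambda$ and $p_n$ of norm one in $L^2(\dV)$ such that $F_n:=(\partial_t+\lambda_n+\cA)p_n\to0$ in $L^2(\dV')$. Testing with $\mathsf Sp_n$ and using Lemma~\ref{lem:garding} gives $\|p_n\|_{L^2(\cZ)}\ge c$. Let $p_{n,k}$ be the Fourier coefficients of $p_n$. Those of $F_n-\cA p_n$, which is bounded in $L^2(\dV')$, are $(\lambda_n+\ii k\omega)p_{n,k}$. Pairing the two sequences yields
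\[
\sum_{k\in\mathbb Z}|\lambda_n+\ii k\omega|\,\|p_{n,k}\|_\cH^2\le C.
\]
The Fourier tails are therefore uniformly small in $L^2(\cZ)$, and each coefficient is precompact in $\cZ$. A subsequence of $p_n$ converges weakly in $L^2(\dV)$ and strongly in $L^2(\cZ)$ to some $p\ne0$.

If $\lambda\ne0$, the last bound gives $p\in L^2(\cV)$, and $\ee^{\lambda t}p$ solves the homogeneous equation. If $\lambda=0$, it gives $\lambda_np_{n,0}\to0$ in $\cH$. Then, with $\bar p$ the mean of $p$, we have $p-\bar p\in L^2(\cV)$ and $(\partial_t+\cA)(p-\bar p)=-\cA\bar p$. In both cases $\ee^{\lambda t}p$ is a Floquet mode by Proposition~\ref{prop:parabolic}(i). This contradiction proves \eqref{periodic}.

\emph{The initial value problem.} Extend $F$ by zero. Let $\beta_0\ge\gamma$ be the least number such that $\ee^{\beta_0T}$ is at least the spectral radius of $\mathsf U(T)$ on $\cH$, and let $\beta_0<\beta\le\beta_0+1$. Let $\mathcal J:\dV\to\dV'$ be the Riesz map. The solution of $\dot z_1+\mathcal Jz_1=0$, $z_1(0)=z_0$, is bounded in $L^\infty(0,\infty;\cH)\cap L^2(0,\infty;\dV)$ by $C\|z_0\|_\cH$. The difference $z_2:=z-z_1$, extended by zero to $t<0$, solves $\dot z_2+\cA z_2=F+(\mathcal J-\cA)z_1$.

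For $\Re\lambda=\beta$, the Floquet transform \cite{kuchment}
\[
p_\lambda(t):=\sum_{k\in\mathbb Z}\ee^{-\lambda(t+kT)}z_2(t+kT)
\]
converges in $L^2_{\rm loc}(\cV)\cap H^1_{\rm loc}(\cV')$. Apply \eqref{periodic} to it and integrate the square over $\Im\lambda$. By Parseval's identity,
\[
\int_0^\infty\ee^{-2\beta t}\|z\|_{\dV}^2\,dt\le C\|z_0\|_\cH^2+C\int_0^\infty\ee^{-2\beta t}\|F\|_{\dV'}^2\,dt,
\]
with $C$ independent of $\beta$. Lemma~\ref{lem:garding} gives $\frac d{dt}(\mathsf Sz,z)_\cH\le C\|z\|_{\dV}^2+C\|F\|_{\dV'}^2$. Hence the same right-hand side bounds
\[
\sup_{t\ge0}\ee^{-2\beta t}\|z\|_\cH^2+\beta\int_0^\infty\ee^{-2\beta t}\|z\|_\cH^2\,dt.
\]
By monotone convergence, these bounds hold at $\beta=\beta_0$.

Suppose that $\beta_0>\gamma$. Then $\beta_0>0$, and the case $F=0$ gives $\sum_k\ee^{-2\beta_0kT}\|\mathsf U(T)^kz_0\|_\cH^2\le C\|z_0\|_\cH^2$. This is impossible, because $\mathsf U(T)$ has an approximate eigenvalue of modulus $\ee^{\beta_0T}$. So $\beta_0=\gamma$, which proves \eqref{global}. The last assertion follows by commuting with rotations.
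\end{proof}

\subsection{Reduction to the shape modes}

Let $Y$ be a real, $L^2$-normalized spherical harmonic of degree $\ell$, and let $L:=\ell(\ell+1)$. Since $\cA$ commutes with $O(3)$, the linearized problem splits into a radial part and, for $\ell\ge1$, the toroidal and poloidal parts
\[
\bw=\frac{g(r,t)}r\,\theta\times\nabla_SY\qquad\text{and}\qquad\bw=\frac{f(r,t)}{r^2}Y\theta+\frac{f_r(r,t)}{Lr}\nabla_SY.
\]
Each nonzero component of a Floquet mode is a Floquet mode, and Proposition~\ref{prop:global} holds on each part separately. The radial part is the linearization of \eqref{RP}. A solution that is smooth in time is also smooth in $r\ge R$, by elliptic regularity for \eqref{lin}. We write
\[
D_t:=\partial_t+ar^{-2}\partial_r,\qquad X:=r^3-R^3=s^3-1,\qquad\text{so that }D_tX=0.
\]

For a poloidal solution, we write the surface perturbation as $h(t)Y$ and identify $\cG$ and $q$ with their coefficients. Put $f_0:=f(R,t)$ and $f_1:=f_r(R,t)$. If $\ell\ge2$, then $f_0=\dot h$. If $\ell=1$, then $h=0$ and $\cG=\dot Rf_0/R^2$. The vorticity is $W(Lr)^{-1}\theta\times\nabla_SY$, where $W:=f_{rr}-Lf/r^2$, and the curl of \eqref{lin} is
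\begin{equation}\label{vort}
W_t+\Big(\frac{aW}{r^2}\Big)_r=\nu\Big(W_{rr}-\frac L{r^2}W\Big),\qquad r>R.
\end{equation}
When $z\in\dV$ and $\dot z\in\cV$, both $W$ and the left-hand side of \eqref{vort} lie in $L^2(dr)$. Hence $W\in H^2(R,\infty)$, which justifies the integrations by parts below. If $r_1$ and $r_2$ move with the radial flow, then for any weight $k$,
\begin{equation}\label{moment}
\frac d{dt}\int_{r_1}^{r_2}kW\,dr=\int_{r_1}^{r_2}\Big[D_tk+\nu\Big(k_{rr}-\frac L{r^2}k\Big)\Big]W\,dr+\nu\big[kW_r-k_rW\big]_{r_1}^{r_2}.
\end{equation}
Define
\[
I:=\int_R^\infty\Big(\frac Rr\Big)^\ell W\,dr,\qquad J:=\int_R^\infty\Big(\frac Rr\Big)^\ell\Big(1-\frac{R^3}{r^3}\Big)W\,dr.
\]
The following three relations hold at the boundary:
\begin{align}
f_1&=-\ell f_0/R-I,\label{b1}\\
W(R)&=2f_1/R-2Lf_0/R^2+6L\dot Rh/R^3,\label{b2}\\
\dot f_1&=\nu W_r(R)-2\nu L\big(f_1/R^2-2f_0/R^3\big)+L\cG.\label{b3}
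\end{align}
The first follows from $r^{-\ell}W=(r^{-\ell}f_r+\ell r^{-\ell-1}f)_r$. The second is the tangential stress condition. The third combines the tangential momentum equation $D_tf_r+Lq=\nu W_r$ with the normal stress condition $2\nu(f/r^2)_r-q=\cG$.

By \eqref{moment}, $\dot I=\ell\dot RJ/R-\nu W_r(R)-\nu\ell W(R)/R$. For $\ell\ge2$, add this to \eqref{b3} and eliminate $f_1$ and $W(R)$. With $d_\ell:=(\ell+2)(2\ell+1)$, we obtain
\begin{gather}
\frac d{dt}\frac{\dot h}R+\frac{2\nu d_\ell}{R^3}\dot h+(\ell+1)\Big[\frac{\sigma(L-2)}{R^4}-\frac{\ddot R}{R^2}-\frac{6\nu(\ell+2)\dot R}{R^4}\Big]h+\frac{\dot R}RJ+\frac{2\nu(\ell+2)}{R^2}I=0,\label{P1}\\
W(R)+\frac2RI=b,\qquad b:=-\frac{2\ell(\ell+2)}{R^2}\dot h+\frac{6L\dot R}{R^3}h.\label{P2}
\end{gather}
Equations \eqref{vort}, \eqref{P1} and \eqref{P2} are Prosperetti's system \cite{prosperetti}, written for $h=R^2\eta$.

\begin{definition}
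A number $\lambda$ with $\Re\lambda\ge0$ is a \emph{shape exponent} of degree $\ell\ge2$ if \eqref{vort}, \eqref{P1} and \eqref{P2} have a nonzero smooth solution such that $\ee^{-\lambda t}(h,W)$ is bounded and $T$-periodic.
\end{definition}

The next three proofs use the following observation. If $\ee^{-\lambda t}F$ is $T$-periodic and $\Re\lambda\ge0$, then $|F(r,t-T)|\le|F(r,t)|$. So, if a periodic barrier dominates $|F|$ for large $r$, a positive supremum of $|F|$ minus the barrier over $t\le0$ is attained. After multiplying the solution by a constant of modulus one and taking real parts, we may assume that $F$ is real and positive at the maximum. If the maximum lies in $r>R$, then $D_t$ of the difference is nonnegative there.

\begin{lemma}\label{lem:toroidal}
There is no toroidal Floquet mode.
\end{lemma}

\begin{proof}
Here \eqref{lin} reads $D_tg=\nu(g_{rr}-Lg/r^2)$, with $g_r=2g/R$ at $r=R$. Since $\nabla\bw\in L^2$, we have $g=O(r^{1/2})$. The barrier $\bar g:=(X+\max R^3)^{1/3}$ satisfies
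\[
D_t\bar g=0,\qquad\bar g\ge r,\qquad\bar g_r\le1,\qquad\bar g_{rr}<2r/\bar g^2\le L\bar g/r^2.
\]
Let $\eps>0$. At an interior positive maximum of $g-\eps\bar g$, we would have $D_t(g-\eps\bar g)<0$. At a positive maximum on $r=R$, we would have $(g-\eps\bar g)_r>2\eps\bar g/R-\eps>0$. Both are impossible. So $|g|\le\eps\bar g$ for every $\eps$, and $g=0$.
\end{proof}

\begin{lemma}\label{lem:translation}
There is no poloidal Floquet mode of degree one.
\end{lemma}

\begin{proof}
For $\ell=1$, relations \eqref{b1}--\eqref{b3} give
\begin{align}
\frac d{dt}(R^2f_1)&=\nu\big(R^2W_r(R)-2RW(R)\big)-2a\int_R^\infty\frac Wr\,dr,\label{t1}\\
R^2f_1&=\frac{R^3}6W(R)-\frac{2R^3}3\int_R^\infty\frac Wr\,dr.\label{t2}
\end{align}
Let $j:=X^{2/3}$, and define the cumulative impulse
\[
P(r,t):=R^2f_1+\int_R^rr'^2W\,dr'+\int_r^\infty(r'^2-j)W\,dr'.
\]
Since $W\in L^2$ and $r^2-j=O(r^{-1})$, this is well defined, and $P=O(r^{5/2})$. Also $P_r=jW$.

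\emph{The equation for $P$.} Apply \eqref{moment} to both integrals and use \eqref{t1}. The terms containing $a$ cancel, and we get
\[
D_tP=\nu\Big(jW_r-j_rW+\int_r^\infty\kappa jW\,dr'\Big),\qquad\kappa:=\frac2{r^2}-\frac{j_{rr}}j=\frac2{r^2}-\frac{4r}X+\frac{2r^4}{X^2}=\frac{2R^6}{r^2X^2}.
\]
An integration by parts turns this into $D_tP=\nu\mathcal KP$, where
\[
\mathcal KP:=P_{rr}-\frac{2j_r}jP_r+\int_r^\infty\big(-\kappa_r(r')\big)\big(P(r')-P(r)\big)\,dr'.
\]
Since $\kappa$ is decreasing, $\mathcal K$ is nonpositive at an interior global maximum. The function $X^{5/3}$ corresponds to $W=5r^2$. As $\kappa jr^2=(2rj-r^2j_r)_r$, we find
\begin{equation}\label{barrier}
\mathcal KX^{5/3}=5\lim_{r\to\infty}(2rj-r^2j_r)=-10R^3.
\end{equation}

\emph{The boundary condition for $P$.} By \eqref{t2},
\begin{equation}\label{Pbc}
P(R)=\frac{R^3}6W(R)+\int_R^\infty eP_r\,dr,\qquad e:=\frac1j\Big(r^2-\frac{2R^3}{3r}\Big)-1=\frac{1+x/3}{(1+x)^{1/3}}-1,
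\end{equation}
where $x:=R^3/X$. The last expression increases with $x$. Thus $e$ is positive and decreasing in $r$. It is $O(X^{-2/3})$ near $r=R$ and $O(r^{-6})$ at infinity.

\emph{The maximum principle.} Suppose that $\Psi:=P-\eps X^{5/3}$ has a positive maximum over $t\le0$. By \eqref{barrier}, $D_t\Psi=\nu\mathcal K\Psi-10\eps\nu R^3$, so the maximum lies on $r=R$. Since $\Psi_r=j(W-5\eps r^2)$, we have $W(R)\le5\eps R^2$ at that time. Moreover,
\[
\int_R^\infty e\Psi_r\,dr=\int_R^\infty(-e_r)\big(\Psi(r)-\Psi(R)\big)\,dr\le0.
\]
Now \eqref{Pbc} yields
\[
\max\Psi=P(R)\le\frac56\eps R^5+5\eps\int_R^\infty ejr^2\,dr\le C\eps.
\]
Hence $|P|\le\eps(X^{5/3}+C)$ for every $\eps>0$. So $P=0$ and $W=0$. Finally, \eqref{t2} and \eqref{b1} give $f_1=f_0=0$, and therefore $f=0$.
\end{proof}

\begin{lemma}\label{lem:shape}
For $\ell\ge2$, the exponents of the poloidal Floquet modes of degree $\ell$ are exactly the shape exponents of degree $\ell$. Every such mode takes values in $\cV_2$ and has $h\not\equiv0$.
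\end{lemma}

\begin{proof}
A Floquet mode has bounded $W$, since $W\in H^2$. It vanishes if $(h,W)=0$, by \eqref{b1}. So its exponent is a shape exponent.

Conversely, let $(h,W)$ belong to a shape exponent. The function $F:=W/r^2$ solves
\[
D_tF=\nu\big(F_{rr}+4F_r/r-(L-2)F/r^2\big).
\]
If $-2<\mu<3$, then $\mu(\mu-1)<L$, and $s^{\mu-2}$ is a strict supersolution for $s\ge s_0$, with $s_0$ large. Compare $F$ with $Cs^{-15/4}+\eps s^{-1}$ on $s\ge s_0$ and let $\eps\to0$. This gives $W=O(r^{-7/4})$. Interior parabolic estimates give the same bound for all derivatives of $W$.

Let $f=O(r^{1/4})$ solve $f_{rr}-Lf/r^2=W$ with $f(R)=\dot h$. The corresponding field $\bw$ and its derivatives are $O(r^{-7/4})$, hence square integrable. By \eqref{vort}, the first equation of \eqref{lin} holds with a pressure of degree $\ell$ and size $O(r^{-3/4})$. Reversing the elimination, \eqref{P1} and \eqref{P2} give \eqref{b2} and \eqref{b3}, which are the stress conditions. We have thus constructed a Floquet mode in $\cV$. It lies in $\cV_2$ because it has a single degree.

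Suppose finally that $h\equiv0$. By \eqref{moment}, $\Gamma(r,t):=\int_r^\infty W\,dr'$ satisfies
\[
D_t\Gamma=\nu\Gamma_{rr}+2\nu L\int_r^\infty\frac{\Gamma(r')-\Gamma(r)}{r'^3}\,dr'.
\]
Since $\Gamma\to0$ at infinity, the right-hand side is negative at an interior positive maximum. At a positive maximum on $r=R$, we have $W(R)\ge0$ and $I=\ell R^\ell\int_R^\infty(\Gamma(R)-\Gamma(r))r^{-\ell-1}dr>0$. This contradicts \eqref{P2}, where $b=0$. Hence $W=0$ and the solution is trivial.
\end{proof}

\begin{corollary}\label{cor:reduction}
For a radially stable pulsation, the Floquet exponents are exactly the shape exponents.
\end{corollary}

The next lemma shows that only finitely many degrees can occur.

\begin{lemma}\label{lem:energy}
Suppose that $M^{-1}\le R\le M$, $M^{-1}\le\sigma\le M$ and $\nu\le M$. There is $c_0=c_0(M)>0$ such that no shape exponent of degree $\ell$ exists if
\[
\delta_R:=\max\big(|\dot R|+|\ddot R|\big)\le c_0\nu\ell.
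\]
\end{lemma}

\begin{proof}
The constants in this proof depend only on $M$. Consider the real or the imaginary part of a Floquet mode. Set
\[
K:=\|\bw\|_{L^2}^2=\int_R^\infty\Big(\frac{f^2}{r^2}+\frac{f_r^2}L\Big)dr,\qquad\mathcal D:=\|\nabla\bw\|_{L^2}^2,\qquad N:=\mathcal D+\ell^3h^2.
\]
Integrating $(f^2/r)_r$ gives $\dot h^2\le C\ell K$. The Cartesian components of $\bw$ have degrees $\ell\pm1$, so $\ell^2\|\bw/r\|_{L^2}^2\le C\mathcal D$. Consequently,
\[
\dot h^2/R^2+f_1^2/L=\|\bw\|_{L^2(r=R)}^2\le C\|\bw/r\|_{L^2}\|\nabla\bw\|_{L^2}\le C\mathcal D/\ell.
\]
Also $\|W\|_{L^2}^2\le2L\mathcal D$, so that $I^2+J^2\le C\ell\mathcal D$.

Testing \eqref{lin} with $\bw$ gives
\begin{multline*}
\frac12\frac d{dt}\Big(K+\frac{\sigma(L-2)}{R^4}h^2\Big)+2\nu\|\ns\bw\|_{L^2}^2\\
=-\int(\bw\cdot\nabla\bU)\cdot\bw\,dx-\frac{2\sigma(L-2)\dot R}{R^5}h^2+\Big(\frac{\ddot R}{R^2}+\frac{12\nu\dot R}{R^4}\Big)h\dot h-\frac{6\nu\dot R}{R^3}hf_1.
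\end{multline*}
By the bounds above, the right-hand side is at most $C\delta_RN/\ell$. Multiplying \eqref{P1} by $h$ gives in the same way
\[
\frac d{dt}\frac{h\dot h}R\le-c\ell^3h^2+C\mathcal D+C\delta_RN/\ell.
\]
For small $\eps=\eps(M)$, the function $E:=K+\sigma(L-2)R^{-4}h^2+\eps\nu h\dot h/R$ is nonnegative. By Korn's inequality, it satisfies $\dot E\le(-c\nu+C\delta_R/\ell)N$. If $c_0$ is small, then $\int_0^\infty h^2\,dt<\infty$. This is impossible when $\Re\lambda\ge0$ and $h\not\equiv0$.
\end{proof}

\subsection{Nonlinear stability and instability}

\begin{theorem}\label{thm:main}
Let $\nu,\sigma>0$, and let $R$ be a radially stable pulsation.
\begin{itemize}
\item[(a)] Suppose that $R$ has no shape exponent. Then there are $\eps,C>0$ such that every initial state with $\|z_0\|_{\cV_2}\le\eps$ generates a unique global solution of \eqref{NS}. It satisfies
\[
\sup_{t\ge0}\|z(t)\|_{\cV_2}^2+\int_0^\infty\big(\|z\|_{\dV_2}^2+|\dot\xi|^2\big)\,dt\le C\|z_0\|_{\cV_2}^2,\qquad\lim_{t\to\infty}\big(\|z(t)\|_{\cV_2}+|\dot\xi(t)|\big)=0.
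\]
In particular, $\varrho-R\to0$ in $C^2(\Sp)$, and $\bu-\bU\to0$ in $H^1\cap L^\infty$.
\item[(b)] Suppose that $R$ has a shape exponent with positive real part. Then there are $\delta_0,C>0$ with the following property. For every small $\eps>0$, there are a solution of \eqref{NS} with $\|z_0\|_{\cV_2}\le C\eps$ and a time $t_\eps\le C|\log\eps|$ such that
\[
|D(t_\eps)\,\triangle\,B|\ge\delta_0\qquad\text{for every ball }B\subset\R^3.
\]
\end{itemize}
\end{theorem}

We call $R$ \emph{asymptotically stable} if the conclusion of (a) holds, and \emph{shape unstable} if the conclusion of (b) holds.

\begin{proof}
Write $z_k:=z(kT)$. We first prove (a). By Corollary~\ref{cor:reduction}, Proposition~\ref{prop:global} applies with $\gamma=0$. Let $\delta$ be small, and suppose that $\|z_k\|_{\cV_2}\le\delta$ for $k<n$. By \eqref{local}, the solution exists on $[0,nT]$ and satisfies $\|z\|_{\cV_2}\le C\delta$ there. By \eqref{Nest}, the contribution of $F=\cN$ to \eqref{global} can be absorbed. Thus
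\begin{equation}\label{apriori}
\sup_{0\le t\le nT}\|z\|_{\cH_2}^2+\int_0^{nT}\|z\|_{\dV_2}^2\,dt\le C\|z_0\|_{\cH_2}^2.
\end{equation}
The smoothing property of $\mathsf U(T)$ and \eqref{local} give
\begin{equation}\label{smoothing}
\|z_{k+1}\|_{\cV_2}\le C\|z_k\|_{\cH_2}+\tfrac12\|z_k\|_{\cV_2},\qquad k<n.
\end{equation}
Hence $\|z_n\|_{\cV_2}\le C\|z_0\|_{\cV_2}$, with $C$ independent of $n$. If $C\eps\le\delta$, induction gives a global solution and the stated bound.

To prove decay, note that $\dot z\in L^2(0,\infty;\dV_2')$ by \eqref{abstract}. So $\|z\|_{\cH_2}^2$ has an integrable derivative and converges as $t\to\infty$. Moreover,
\[
\|z(t)\|_{\cH_2}^2=(z_0,z(t))_{\cH_2}+\int_0^t\langle\dot z(t'),z(t)\rangle\,dt'\le(z_0,z(t))_{\cH_2}+C\sqrt t\,\|z(t)\|_{\dV_2}.
\]
By \eqref{apriori}, the last term tends to zero along a sequence $t_n\to\infty$. Along this sequence $z$ is bounded in $\cH_2$ and tends to zero in $\dV_2$, so it tends to zero weakly in $\cH_2$. The limit of $\|z\|_{\cH_2}$ is therefore zero. Now \eqref{smoothing} and \eqref{local} give $z(t)\to0$ in $\cV_2$. This proves (a).

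For (b) we use the usual argument with a nearly fastest growing mode; compare \cite{GS}. Let $\gamma_*>0$ be the supremum of the real parts of the Floquet exponents. Choose an exponent $\lambda$ and a number $\gamma$ with $\gamma_*<\gamma<2\Re\lambda$, and set $\mu:=\ee^{\lambda T}$. Proposition~\ref{prop:global} and smoothing give $\|\mathsf U(T)^k\|_{\cL(\cV_2)}\le C\ee^{\gamma kT}$. By Corollary~\ref{cor:reduction} and Lemma~\ref{lem:shape}, $\lambda$ has a mode $\varphi$ in $\cV_2$ whose surface component equals a harmonic $Y$ of degree $\ell\ge2$ at some time $t_0\in[0,T]$.

Take $z_0=\eps\Re\varphi(0)$. By \eqref{local},
\[
\big\|z_k-\eps\Re\big(\mu^k\varphi(0)\big)\big\|_{\cV_2}\le C\sum_{i<k}\ee^{\gamma(k-1-i)T}\|z_i\|_{\cV_2}^2.
\]
Since $\ee^{\gamma T}<|\mu|^2$, induction bounds the right-hand side by $C(\eps|\mu|^k)^2$ as long as $\eps|\mu|^k\le\delta$, for any sufficiently small $\delta$. We also have $\max(|\Re\mu^{k-1}|,|\Re\mu^k|)\ge c|\mu|^k$. So, for one of the last two admissible values of $k$, at the time $t_\eps:=t_0+kT$,
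\[
\|h\|_{H^{7/2}}\le C\delta,\qquad\Big|\int_{\Sp}hY\Big|\ge c\delta-C\delta^2.
\]
Let $B$ be a ball with $|D(t_\eps)\triangle B|\le\delta$. Its center and radius are within $C\delta$ of $\xi$ and $R$. Its boundary is therefore given by $r^3=R^3+3h_B$, where $h_B$ has degree at most one up to an error $O(\delta^2)$. Thus
\[
|D(t_\eps)\triangle B|=\int_{\Sp}|h-h_B|\ge c\Big|\int_{\Sp}(h-h_B)Y\Big|\ge c\delta-C\delta^2.
\]
Fixing a small $\delta$ proves (b).
\end{proof}

\section{Examples: stable driving and the parametric threshold}\label{sec:examples}

For harmonic driving we take
\begin{equation}\label{harmonic}
p_\infty(t)=p_0-A\cos\omega t,\qquad p_0=p_g(4\pi/3)-2\sigma,
\end{equation}
so that the rest radius is one. Let $\kappa_b:=-\frac{4\pi}3p_g'(\frac{4\pi}3)$ be the bulk modulus of the gas, and assume that $3\kappa_b>2\sigma$. The Minnaert frequency and the frequencies of the surface modes are given by
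\[
\Omega_M^2:=3\kappa_b-2\sigma,\qquad\Omega_\ell^2:=\sigma(\ell-1)(\ell+1)(\ell+2).
\]
The zeros of $Q(\omega):=\omega^2-4\ii\nu\omega-\Omega_M^2$ are the leading-order resonances of a spherical bubble obtained in \cite{AFJL}.

\subsection{Weak driving and slow driving}

\begin{corollary}
Fix $\nu,\sigma>0$. An asymptotically stable pulsation exists in each of the following cases.
\begin{itemize}
\item[(a)] The driving is \eqref{harmonic}, with any $\omega>0$ and with $A$ sufficiently small.
\item[(b)] The gas is polytropic and $p_\infty(t)=p_*(\eps t)$, where $p_*$ is any smooth positive periodic function and $\eps$ is sufficiently small.
\end{itemize}
\end{corollary}

\begin{proof}
In case (a), the rest state is an exponentially stable equilibrium of \eqref{RP}. It continues to a radially stable pulsation with $\delta_R=O(A)$.

In case (b), the equation $p_g(4\pi R_*^3/3)-2\sigma/R_*=p_*$ defines a smooth positive periodic function $R_*$. These frozen equilibria are uniformly exponentially stable, since $3\varkappa p_g>2\sigma/R_*$. For small $\eps$, the linearization of \eqref{RP} along $(R_*(\eps t),0)$ is then exponentially stable, uniformly in $\eps$. The contraction principle gives a radially stable pulsation $R=R_*(\eps t)+O(\eps)$ with $\delta_R=O(\eps)$.

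In both cases Lemma~\ref{lem:energy} excludes all shape exponents, and Theorem~\ref{thm:main}(a) applies.
\end{proof}

The ratio $\max R/\min R$ in (b) can be arbitrarily large.

\subsection{Small viscosity}

We now fix $\sigma$ and let $\nu\to0$. The main task is to control the vorticity terms $I$ and $J$ in \eqref{P1}. Fix $\ell\ge2$, and consider a real poloidal solution of the linearized problem with data in $\cV$. It is smooth for $t>0$.

Define $\widetilde W(s,t)$ by $\widetilde W\,ds=W\,dr$. Up to a gradient, $\mm$ is the pull-back of $\bw$ as a one-form, so $\widetilde W$ is the vorticity profile of $\mm$. The poloidal profile $\chi$ of $\mm-\cR(\mm\cdot\theta)$ therefore satisfies $\chi_{ss}-L\chi/s^2=\widetilde W$ and $\chi(1)=0$. Set
\[
\cE:=\int_1^\infty\Big(\chi_s^2+\frac L{s^2}\chi^2\Big)ds,\qquad\tilde I:=\int_1^\infty s^{-\ell}\widetilde W\,ds=-\chi_s(1),
\]
and write $\|W\|$ for the norm in $L^2(dr)$. For irrotational data, $\cE(0)=0$, while $h(0)$ and $\dot h(0)$ can be prescribed freely.

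\begin{lemma}\label{lem:vorticity}
Let $\epsilon_R:=\max|R-1|$ and $m_W:=\min(\|W\|,\cE^{1/2})$. Then $|I|+|\tilde I|\le C\|W\|$, $|J|\le Cm_W$, and
\begin{equation}\label{Edot}
\dot\cE\le-c\nu\|W\|^2+C\nu\epsilon_R^2m_W^2+2\nu R^2b\tilde I.
\end{equation}
The constants depend only on $\ell$ and on upper bounds for $R$ and $1/R$.
\end{lemma}

\begin{proof}
The bounds by $\|W\|$ follow from the Cauchy--Schwarz inequality. For a weight $k$ with $k(1)=0$, an integration by parts gives
\begin{equation}\label{dual}
\Big|\int_1^\infty k\widetilde W\,ds\Big|^2\le\cE\int_1^\infty\Big(k_s^2+\frac L{s^2}k^2\Big)ds.
\end{equation}
The weights of $J$ and of $I-\tilde I$ vanish at $s=1$. Hence $|J|\le Cm_W$ and $|I-\tilde I|\le C\epsilon_Rm_W$.

By \eqref{vort}, and since $\chi_r(R)=-R^2\tilde I$,
\[
\frac12\dot\cE=-\int_1^\infty\chi\,\partial_t\widetilde W\,ds=-\nu\int_R^\infty W\Big(\chi_{rr}-\frac L{r^2}\chi\Big)dr+\nu R^2W(R)\tilde I.
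\]
Since $s_r=r^2/s^2$,
\[
\chi_{rr}-\frac L{r^2}\chi=\frac{r^2}{s^2}W+O(\epsilon_R)\big(s^{-4}|\chi_s|+s^{-5}|\chi|\big).
\]
Variation of constants gives $|\chi|+s|\chi_s|\le Cs^{3/2}\|W\|$. So the last term has $L^2$ norm at most $C\epsilon_Rm_W$. Finally, $W(R)=b-2I/R$ by \eqref{P2}, and $-I\tilde I\le(I-\tilde I)^2/4$. These estimates prove \eqref{Edot}.
\end{proof}

The first consequence is that the inviscid instability persists at any amplitude.

\begin{theorem}
Let $R_\nu$ be radially stable pulsations of period $T$ for the viscosity $\nu$, and suppose that $R_\nu\to R_0>0$ in $C^2$ as $\nu\to0$. Suppose that, for some $\ell\ge2$, Plesset's equation
\begin{equation}\label{plesset}
\frac d{dt}\frac{\dot h}{R_0}+\Big(\frac{\Omega_\ell^2}{R_0^4}-(\ell+1)\frac{\ddot R_0}{R_0^2}\Big)h=0
\end{equation}
has a Floquet multiplier of modulus greater than one. Then $R_\nu$ is shape unstable for small $\nu$.
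\end{theorem}

\begin{proof}
As a system for $x=(h,\dot h/R_0)$, equation \eqref{plesset} has trace zero and is therefore hyperbolic. In a real $2T$-periodic Floquet basis, it reads $\dot x_\pm=\pm\beta x_\pm$ with $\beta>0$. A multiple $\cQ(t,x)$ of $x_-^2-x_+^2$ thus satisfies $\dot\cQ\le-|x|^2$ along its solutions.

Now let $x=(h,\dot h/R_\nu)$ come from the viscous problem. By \eqref{P1} and Lemma~\ref{lem:vorticity}, $x$ solves the same system up to an error $o(1)|x|+O(\cE^{1/2}+\nu\|W\|)$. Hence
\[
\dot\cQ\le-\tfrac12|x|^2+C_1\cE+C\nu^2\|W\|^2,\qquad\dot\cE\le-c\nu\|W\|^2+C\nu(|x|^2+\cE).
\]
Choose $c_1>0$ with $c_1|\cQ|\le|x|^2/4$, and put $E:=\cQ+2C_1\cE/c_1$. For small $\nu$,
\[
\dot E\le-\tfrac14|x|^2+2C_1\cE\le c_1E.
\]
Take irrotational data with $\cQ<0$. Then $\cQ\le E\le\ee^{c_1t}E(0)<0$, so $|x|$ grows exponentially. Since $|x|\le C\|z\|_\cH$, Proposition~\ref{prop:global} yields a Floquet exponent with positive real part. Corollary~\ref{cor:reduction} and Theorem~\ref{thm:main}(b) complete the proof.
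\end{proof}

Near the threshold, growth and damping are both of order $\nu$. The vorticity terms in \eqref{P1} then have coefficients of the same order, and a finer argument is needed.

\begin{theorem}\label{thm:threshold}
Fix $n\ge2$, $\alpha>0$ and $\varsigma\in\R$, and let $\omega=2\Omega_n+2\nu\varsigma$. Let $R_\nu$ be radially stable pulsations of period $2\pi/\omega$ such that
\[
R_\nu(t)=1+\alpha\nu\cos\omega t+o(\nu)\quad\text{in }C^2\qquad\text{as }\nu\to0.
\]
Define
\[
\alpha_c:=\frac{4\sqrt{d_n^2+\varsigma^2}}{(4n-1)\Omega_n}.
\]
For sufficiently small $\nu$, the pulsation $R_\nu$ is asymptotically stable if $\alpha<\alpha_c$ and shape unstable if $\alpha>\alpha_c$.
\end{theorem}

\begin{proof}
Since $\delta_R=O(\nu)$, Lemma~\ref{lem:energy} leaves a finite set of degrees that is independent of $\nu$. It suffices to study each fixed $\ell\ge2$.

\emph{The surface amplitude.} Let $y:=\dot h/R+\ii\Omega_\ell h$. By \eqref{P1} and Lemma~\ref{lem:vorticity},
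\[
\dot y=\ii\Omega_\ell y-\nu d_\ell(y+\bar y)+\ii\alpha\nu\cos(\omega t)\,(c_1y+c_2\bar y)+o(\nu)|y|+O(\nu)\|W\|,
\]
where
\[
c_1=\frac{(\ell+1)\omega^2-3\Omega_\ell^2}{2\Omega_\ell},\qquad c_2=\frac{5\Omega_\ell^2-(\ell+1)\omega^2}{2\Omega_\ell}.
\]
Multiply $y$ by $\ee^{-\ii\Omega_\ell t}$ if $\ell\ne n$, and by $\ee^{-\ii\omega t/2}$ if $\ell=n$. The explicit coefficients in the resulting equation are $\nu$ times trigonometric polynomials whose nonzero frequencies stay away from zero. A real-linear change of variable within $O(\nu)$ of the identity removes the oscillating terms. The new variable $x\in\mathbb C=\R^2$ satisfies
\[
\dot x=\nu\mathsf Bx+o(\nu)|x|+O(\nu)\|W\|,\qquad
\mathsf Bx=\begin{cases}-d_\ell x,&\ell\ne n,\\ -(d_n+\ii\varsigma)x-\frac\ii4(4n-1)\Omega_n\alpha\,\bar x,&\ell=n.\end{cases}
\]
For $\ell=n$, the eigenvalues of $\mathsf B$ are
\[
-d_n\pm\sqrt{(4n-1)^2\Omega_n^2\alpha^2/16-\varsigma^2}.
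\]
Since $\alpha\ne\alpha_c$, neither the determinant nor the trace of $\mathsf B$ vanishes. Lyapunov's equation therefore gives a quadratic form $\cQ$ whose derivative along $\mathsf B$ is $-|x|^2$. It is indefinite if $\ell=n$ and $\alpha>\alpha_c$, and positive definite otherwise. For small $\nu$,
\begin{equation}\label{Qdot}
\frac d{dt}\cQ(x)\le-\tfrac34\nu|x|^2+C\nu|x|\|W\|.
\end{equation}

\emph{The vorticity.} Here $\epsilon_R=O(\nu)$ and $R^2b=-2\ell(\ell+2)\dot h+O(\nu)|h|$. Thus \eqref{Edot} becomes
\[
\dot\cE\le-c\nu\|W\|^2-4\ell(\ell+2)\nu\dot h\tilde I+C\nu^2|x|\|W\|.
\]
We show that the middle term is almost a time derivative. Given $\delta>0$, choose $k\in C_0^\infty(1,\infty)$ within $\delta$ of $s^{-\ell}$ in $L^2$, and let $I_k:=\int k\widetilde W\,ds$. By \eqref{moment} and \eqref{dual},
\[
|\tilde I-I_k|\le C\delta\|W\|,\qquad|\dot I_k|\le C_\delta\nu\|W\|,\qquad|I_k|\le C_\delta\cE^{1/2}.
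\]
The corrected energy $\widetilde\cE:=\cE+4\ell(\ell+2)\nu hI_k$ therefore satisfies
\begin{equation}\label{Etilde}
\widetilde\cE\ge-C_\delta\nu^2|x|^2,\qquad\frac d{dt}\widetilde\cE\le-c\nu\|W\|^2+(C\delta+C_\delta\nu)\nu|x|\|W\|.
\end{equation}

\emph{Conclusion.} Let $E:=\cQ(x)+\Theta\widetilde\cE$. Choose first $\Theta$ large, then $\delta$ small, and then $\nu$ small. By \eqref{Qdot} and \eqref{Etilde},
\[
\dot E\le-\tfrac12\nu|x|^2.
\]
If $\cQ$ is positive definite, then $E\ge0$ and $\int_0^\infty h^2\,dt<\infty$ for every solution. By Lemma~\ref{lem:shape}, there is no shape exponent of degree $\ell$. For $\alpha<\alpha_c$ this holds for all $\ell$, and Theorem~\ref{thm:main}(a) applies.

If $\alpha>\alpha_c$, take $\ell=n$ and irrotational data with $E(0)<0$. Since $E\ge-C|x|^2$, we have $\dot E\le c\nu E$, and $|x|$ grows exponentially. Proposition~\ref{prop:global}, Corollary~\ref{cor:reduction} and Theorem~\ref{thm:main}(b) show that $R_\nu$ is shape unstable.
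\end{proof}

It remains to express the threshold in terms of the driving pressure.

\begin{corollary}\label{cor:pressure}
Fix $n\ge2$, $\varsigma\in\R$ and $\vartheta>0$. Consider the driving \eqref{harmonic} with $\omega=2\Omega_n+2\nu\varsigma$ and $A=\vartheta A_c$, where $A_c$ is given by \eqref{Ac}. Assume that either $\Omega_M/\Omega_n$ is not an integer, or $\Omega_M=2\Omega_n$. For sufficiently small $\nu$, there is a radially stable pulsation of amplitude $O(\nu)$. It is asymptotically stable if $\vartheta<1$ and shape unstable if $\vartheta>1$.
\end{corollary}

\begin{proof}
Put $\alpha:=\vartheta\alpha_c$, so that $A=\alpha\nu|Q(\omega)|$, and write $R=1+\nu x$. Equation \eqref{RP} becomes
\[
\ddot x+4\nu\dot x+\Omega_M^2x=\alpha|Q(\omega)|\cos\omega t+\nu q_2(x,\dot x)+O(\nu^2)+O\big(\nu|Q(\omega)|\big),
\]
where $q_2$ is a quadratic form. In the time variable $\omega t$, the period is fixed and the equation depends smoothly on $\nu\ge0$.

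Suppose that $\Omega_M/\Omega_n$ is not an integer. At $\nu=0$ there is a harmonic solution of amplitude $\alpha$, and its multipliers $\ee^{\pm\ii\pi\Omega_M/\Omega_n}$ are not real. This solution persists for small $\nu$. Its multipliers remain complex conjugate, and their product is $\exp(-4\nu\int_0^TR^{-2}dt)<1$. So it is radially stable.

If $\Omega_M=2\Omega_n$, then $Q(\omega)=O(\nu)$, and the equation is an $O(\nu)$ perturbation of $\ddot x+\omega^2x=0$. The quadratic form does not contribute to the first-order averaged system. That system is therefore the one of the forced and damped linear oscillator, which has an exponentially stable equilibrium of amplitude $\alpha$. The averaging theorem \cite[Theorem~4.1.1]{GH} gives an exponentially stable periodic solution within $O(\nu)$ of it.

In both cases, after a shift of time, $R=1+\alpha\nu\cos\omega t+O(\nu^2)$ in $C^2$. Theorem~\ref{thm:threshold} applies.
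\end{proof}

In the first case $A_c$ is of order $\nu$, and in the second it is of order $\nu^2$. At the exact resonance $\omega=\Omega_M=2\Omega_n$, for a liquid of density $\rho$ and dynamic viscosity $\mu$ and a bubble of rest radius $R_e$, formula \eqref{Ac} reads
\[
A_c=\frac{32(n+2)(2n+1)}{4n-1}\,\frac{\mu^2}{\rho R_e^2}.
\]

\section{Discussion: remaining questions}\label{sec:discussion}

Theorem~\ref{thm:main} does not cover a pulsation that has shape exponents, all of which are purely imaginary. In that case we expect the nonlinear terms to decide stability, and non-spherical oscillations to bifurcate. The theorem also gives no rate of decay. For the center of the bubble, it shows that the velocity is square integrable and tends to zero, but not that the position converges. Such statements should require stronger localization of the initial vorticity.

The liquid here is incompressible and the gas pressure is uniform. Radiation damping and the higher-order acoustic modes discussed in \cite{AFJL} are therefore absent. Lemmas~\ref{lem:toroidal} and~\ref{lem:translation} use neither the gas law nor \eqref{RP}, so they hold for every smooth positive periodic radius. They do use incompressibility and the spherical shape of the reference bubble. A compressible liquid, or several interacting bubbles, would need a different treatment of the translational modes.

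\appendix

\section{Proof of Lemma~\ref{lem:structure}}\label{app}

\emph{Product estimates.} Since $H^2(\Sp)$ is an algebra, we have $Y^\infty\cdot Y^p\subset Y^p$ and $Y^2\cdot Y^2\subset Y^1$. For functions supported in $s\le2$, we have $H^2\subset Y^2$ and $H^3\subset Y^\infty$. Integration along rays and Hardy's inequality give
\begin{equation}\label{ray}
\|\bv\|_{Y^\infty}+\|\bv/s\|_{Y^2}\le C\|\nabla\bv\|_{Y^2},\qquad\sup_{s\ge1}\|\bz(s\,\cdot)\|_{L^2(\Sp)}\le C\|\nabla\bz\|_{L^2}.
\end{equation}
Consider a functional
\begin{equation}\label{functional}
\bz\mapsto\int_\cO\big(F_0\cdot\bz+F_1:\nabla\bz\big)\,dy+\int_{\Sp}F_2\cdot\bz.
\end{equation}
Rotations act on it through the coefficients $F_i$. By \eqref{ray} and the trace theorem, its norm in $(\dot V_\sigma')_2$ is at most $C(\|F_0\|_{Y^1}+\|F_1\|_{Y^2}+\|F_2\|_{H^{3/2}})$.

At $h=0$, the matrices $\nabla\Phi$, $(\nabla\Phi)^{-1}$, $\bB$ and $\bM$ differ from $\bI$ by $O(s^{-3})$, and this bound is preserved by time and angular derivatives. Their gradients are $O(s^{-4})$. For small $h\in H^{7/2}$, each of them changes by a smooth $H^3$-valued function of $(t,h)$, supported in $s\le2$.

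\emph{The momentum.} We have $\mathbb P\mathbf f=\mathbf f-\nabla\pi$, where $\Delta\pi=\nabla\cdot\mathbf f$ and $\pi\in L^6$ vanishes on $\Sp$. By elliptic regularity, $\mathbb P$ is bounded on $H^1$. Let $\bM_0$ be the value of $\bM$ at $h=0$. The operator $\mathbb P\bM_0$ is positive and self-adjoint on $H_\sigma$, and its inverse is
\[
S\mm=\bM_0^{-1}(\mm+\nabla\pi),\qquad\nabla\cdot(\bM_0^{-1}\nabla\pi)=-\nabla\cdot\big((\bM_0^{-1}-\bI)\mm\big),\qquad\pi|_{\Sp}=0.
\]
Hence $\|S\mm-\mm\|_{L^2}\le C\|s^{-3}\mm\|_{L^2}$ and $\|S\mm-\mm\|_{H^1}\le C\|\nabla\mm\|_{L^2}$. The same bounds hold for $\mathbb P\bM_0-1=\mathbb P(\bM_0-\bI)$. This proves the assertions about $S$.

The operators $\mathbb P$ and $S$ commute with rotations. By the product estimates, $\mathbb P(\bM-\bM_0)$ maps $(\dot V_\sigma)_2$ to $(V_\sigma)_2$ with norm $O(\|h\|_{H^{7/2}})$. So $\mathbb P\bM$ is invertible on both spaces for small $h$, and its inverse is smooth in $(t,h)$.

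\emph{The kinematic equation.} The trace $\bv\cdot\theta$ and the vector $\mathbf N$ lie in $H^{5/2}(\Sp)$, and $\int_{\Sp}\theta\otimes\mathbf N=\frac{4\pi}3R^2\bI+O(\|h\|_{H^{7/2}})$. Therefore $\dot\xi\in\R^3$ and $\partial_th\in H^{5/2}_*$ are smooth functions of $t$ and of small $z\in\dV_2$. They vanish at $z=0$.

\emph{The momentum equation.} In the reference coordinates,
\[
(\partial_t+\bu\cdot\nabla)\bp=(\partial_t\bB)\bz+\nabla(\bB\bz)(\nabla\Phi)^{-1}\mathbf b,\qquad\mathbf b:=\bB\bv-\dot\xi-|\Phi|^{-2}(\partial_t\hat h)\,\theta,
\]
and $\|\mathbf b\|_{Y^\infty}\le C\|z\|_{\dV_2}$. Every term on the right of \eqref{weak} has the form \eqref{functional}, as follows.
\begin{itemize}
\item[(1)] The fields $s\,\partial_t\bB$ and $s\,(\nabla\bU)(\xi+\Phi)$ lie in $Y^2$, because they are $O(s^{-2})$ at infinity and $\partial_t\hat h\in H^3$. Multiplied by $\bv/s\in Y^2$ and by coefficients in $Y^\infty$, they give terms $F_0\in Y^1$.
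\item[(2)] We have $\nabla\bB\in Y^2$, and hence $\nabla(\bB\bv)\in Y^2$ by \eqref{ray}. The viscous term gives $F_1\in Y^2$ and $F_0\in Y^2\cdot Y^2\subset Y^1$.
\item[(3)] The boundary term gives $F_2=-|\mathbf N|\bB^\top\mathbf g$. The curvature is a smooth function of $h\in H^{7/2}$ with values in the algebra $H^{3/2}(\Sp)$, so $F_2\in H^{3/2}$.
\item[(4)] The term containing $\mathbf b$ has $\|F_0\|_{Y^1}+\|F_1\|_{Y^2}\le C\|\bv\|_{Y^2}\|\mathbf b\|_{Y^\infty}\le C\|z\|_{\cV_2}\|z\|_{\dV_2}$.
\end{itemize}
The terms (1)--(3) and the kinematic equation define a smooth map from a neighborhood of $0$ in $\dV_2$ to $\dV_2'$. It vanishes at zero by \eqref{RP}. Its derivative there is $-\cA(t)$, and its Taylor remainder is $O(\|z\|_{\dV_2}^2)$. The term (4) is smooth on $\cV_2$ and satisfies the bound in \eqref{Nest}. This proves \eqref{abstract} and \eqref{Nest}. The remaining properties of $\cA$ follow from \eqref{A}, Hardy's inequality and the trace theorem. \qed

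\end{document}
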